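\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{problem*}{Problem}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}

\begin{document}

\title{Genericity and the word problem for countable amenable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Polish space $\cA$ of amenable group structures on
$\N$ and prove that all of its isomorphism classes are meager: there
is no generic amenable group. We also determine the unavoidable
subgroups. A finitely generated amenable group embeds in comeagerly
many members of $\cA$, or equivalently in every existentially closed
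amenable group, exactly when its word problem is hyperarithmetical.
Yet there is a finite system of equations and inequations which has
amenable solutions, none of which generates a group with
hyperarithmetical word problem. Lastly, the universal theory of
amenable groups is $\Pi^1_1$-complete. The same results hold for
groups without non-abelian free subgroups.
\end{abstract}

\maketitle

\section{Introduction}

A class of countable structures can usually be made into a topological
space, in which two structures are close if they agree on a large
finite set. When this space is Polish, Baire category gives a meaning
to the typical behavior of its members. The first thing to decide is
whether there is a \emph{generic} structure, that is, one whose
isomorphism class is comeager. The random graph and the order of the
rationals are familiar examples. If there is none, one may still ask
which substructures a typical member must contain.

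For the class of all groups both questions are governed by the word
problem. By theorems of B.~H.~Neumann \cite{Ne} and Macintyre
\cite{Mac}, a finitely generated group embeds in every existentially
closed group if and only if its word problem is solvable, and a group
with unsolvable word problem is omitted generically. Miller \cite{Mi}
found a non-trivial finitely presented group all of whose non-trivial
quotients have unsolvable word problem. A typical countable group
contains one of these quotients, but omits any given one, so there is
no generic countable group; see \cite{Hod,GKL}.

Goldbring, Kunnawalkam Elayavalli and Lodha \cite{GKL} studied the
Polish spaces attached to several classes of groups, among them the
amenable groups and the groups without free subgroups, and took up the
question of which of these spaces have a comeager isomorphism class.
They answered it negatively for all groups and for left-orderable
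groups. Further classes were treated by Ivanov and Majcher \cite{IM},
and generic groups were recently shown to exist in several classes of
nilpotent groups \cite{DMRS}. To our knowledge the amenable case has
remained open, and our purpose is to settle it.

Let $\cA$ be the set of amenable group operations on $\N$, with the
topology it inherits from $\N^{\N\times\N}$.

\begin{thm}\label{thm:meager}
Every isomorphism class in $\cA$ is meager. Moreover, for every
countable group $L$, the members of $\cA$ that embed in $L$ form a
meager set.
\end{thm}

We follow the plan of Hochman's proof that there is no generic
$\Z^d$-action on the Cantor set for $d\geq2$ \cite{Ho}. Conditions of
finite type are open; an object that is isolated by such conditions is
simple in the sense of recursion theory; and one can write down a
condition of finite type all of whose solutions are complicated. In
\cite{Ho} this condition is a shift of finite type of non-trivial
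Medvedev degree, each point of which computes a member of an
effectively closed set without computable points.

For amenable groups non-computability is not enough. Amenability is
only a $G_\delta$ condition, and together with finitely many equations
and inequations it can isolate very complicated groups. The next
theorem locates the threshold. Recall that the hyperarithmetical sets
are those computable from some iterate of the Turing jump along a
recursive ordinal.

\begin{thm}\label{thm:hyp}
For a finitely generated amenable group $G$ the following are
equivalent.
\begin{enumerate}
\item The word problem of $G$ is hyperarithmetical.
\item $G$ embeds in every existentially closed amenable group.
\item The members of $\cA$ containing a copy of $G$ form a comeager set.
\item The members of $\cA$ containing a copy of $G$ form a non-meager set.
\end{enumerate}
\end{thm}

Thus Macintyre's theorem is false for amenable groups. For example,
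Kharlampovich's finitely presented solvable group with unsolvable word
problem \cite{Kh} cannot be omitted. To carry out Hochman's plan we
need a finite condition whose amenable solutions all lie beyond the
hyperarithmetical hierarchy.

\begin{thm}\label{thm:hard}
There is a finite system of group equations and inequations which has
a solution in an elementary amenable group, and such that no solution
in an amenable group generates a group with hyperarithmetical word
problem.
\end{thm}

In the space of marked groups this gives an elementary amenable group
that is not a limit of finitely presented, or even recursively
presented, amenable groups. It is the counterpart of Hochman's theorem
that some minimal actions are not limits of minimal shifts of finite
type. Among all marked groups the finitely presented ones are dense,
although those with solvable word problem are not \cite{CGP}.

Macintyre's argument uses the fact that the universal sentences true
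in all groups can be enumerated by a machine. The universal sentences
true in all amenable groups form an undecidable set by \cite{Kh}. We
find its exact complexity, which is the largest that its definition
allows.

\begin{thm}\label{thm:theory}
The universal theory of amenable groups is $\Pi^1_1$-complete. Given a
finite presentation and a word, it is $\Sigma^1_1$-complete to decide
whether the word survives in some amenable quotient.
\end{thm}

All four theorems remain true, with the same proofs, if ``amenable''
is replaced by ``without non-abelian free subgroups''. The solution
provided by Theorem \ref{thm:hard} is still elementary amenable.

The link between amenability and $\Sigma^1_1$ sets is the following.
In an amenable group every pair of elements satisfies some relation,
so a sequence of pairs defines a function $f:\N\to\N$, which records
the lengths of their shortest relations. We use equations to force $f$
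to dominate an infinite path through a prescribed recursive tree.

Section \ref{sec:space} treats the topology of $\cA$ and proves that
unavoidable subgroups are hyperarithmetical. In Section
\ref{sec:finite} we replace recursively enumerable sets of equations
by finite ones without losing amenable solutions. Section
\ref{sec:generic} contains the coding of trees and the proofs of the
theorems above, and Section \ref{sec:problems} records two questions.

\section{The space of amenable groups}\label{sec:space}

\subsection{Classes of groups}

From now on $\cC$ is either the class of amenable groups or the class
of groups without non-abelian free subgroups, and $\cA$ is the space
of group operations on $\N$ that belong to $\cC$. We use only the
following standard properties.
\begin{itemize}
\item $\cC$ contains the finite and the abelian groups, and is closed
under subgroups, extensions and directed unions.
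\item $\cC$ does not contain the free group $F_2$.
\item $\cA$ is an arithmetical $G_\delta$ subset of $\N^{\N\times\N}$.
\end{itemize}
For amenable groups the last property comes from F{\o}lner's
criterion. For the other class it comes from the condition that every
pair of elements satisfies a non-trivial relation. In particular $\cA$
is Polish.

\begin{defn}
A group is \emph{elementary over} $G$ if it lies in the smallest class
that contains $G$, the finite groups and the abelian groups, and is
closed under subgroups, extensions and directed unions.
\end{defn}

This relation is transitive. If $G$ is in $\cC$, or is elementary
amenable, then so is every group elementary over $G$.

We write $[a,b]=aba^{-1}b^{-1}$. If $K$ acts on a set $\Omega$, then
$K$ acts on the group $P^\Omega$ of functions $\Omega\to P$ by
$(\kappa f\kappa^{-1})(\omega)=f(\kappa^{-1}\omega)$. The finitely
supported functions form the subgroup $P^{(\Omega)}$. In the wreath
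product $P\wr K=P^{(K)}\rtimes K$ we identify $P$ with the functions
supported at $1$.

\subsection{Topology of $\cA$ and finite systems}

A \emph{system} is a finite set of equations $w=1$ and inequations
$w\neq1$, where the $w$ are group words. Unless we say otherwise,
systems have no coefficients. The basic open subsets of $\cA$ are
obtained by prescribing finitely many entries of the multiplication
table. For a word $w$ and a tuple $\bar n$ from $\N$, the condition
$w(\bar n)=1$ is clopen.

A group $L\in\cC$ is \emph{existentially closed} if every system with
coefficients in $L$ that is solvable in an overgroup belonging to $\cC$
is solvable in $L$. The next lemma is well known; see \cite{Hod,GKL}.

\begin{lem}\label{lem:ec}
The existentially closed groups are comeager in $\cA$. A system that
is solvable in some member of $\cC$ is solvable in every existentially
closed member of $\cC$.
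\end{lem}

\begin{proof}
Fix a system $\Sigma$ with coefficients in $\N$ and a non-empty basic
open set $W$. Suppose that some $L\in W$ has an overgroup in $\cC$
solving $\Sigma$. We may take the overgroup countable, and enumerate
it without changing the finitely many numbers mentioned by $W$ and
$\Sigma$. So $\Sigma$ is solvable throughout a non-empty open subset
of $W$. Consequently, on a dense open set, $\Sigma$ is either solvable
or not solvable in any overgroup from $\cC$. Intersecting over all
$\Sigma$ proves the first statement. For the second, if $\Sigma$ is
solvable in $G\in\cC$, use the overgroup $L\times G$ of $L$.
\end{proof}

\subsection{Hyperarithmetical sets and trees}

A \emph{tree} is a set $T$ of finite sequences of natural numbers,
called nodes, that is closed under initial segments. We write $[T]$
for its set of infinite paths. We need the following classical facts,
due essentially to Kleene; see \cite[Chapter 16]{Ro}. All classes are
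lightface.
\begin{enumerate}
\item[(K1)] A subset of $\N$ is hyperarithmetical if and only if it is
both $\Sigma^1_1$ and $\Pi^1_1$, and then its singleton is a
$\Sigma^1_1$ subset of $\{0,1\}^\N$. The hyperarithmetical sets are
closed under Turing reducibility and the Turing jump.
\item[(K2)] Every $\Sigma^1_1$ subset of $\{0,1\}^\N$ equals
$\{p\bmod 2:p\in[T]\}$ for some recursive tree $T$.
\item[(K3)] Some recursive tree has an infinite path but no
hyperarithmetical infinite path.
\item[(K4)] There is a uniformly recursive sequence of trees $T_n$ for
which the set $\{n:[T_n]\neq\emptyset\}$ is $\Sigma^1_1$-complete.
\end{enumerate}

\subsection{Unavoidable subgroups}

\begin{prop}\label{prop:omit}
Let $G$ be finitely generated. If the members of $\cA$ containing a
copy of $G$ form a non-meager set, then the word problem of $G$ is
hyperarithmetical.
\end{prop}

\begin{proof}
Write $G=F_r/N$. The set in question is the union, over
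$\bar n\in\N^r$, of the closed sets
\[
X_{\bar n}=\{L\in\cA:\text{for all }w\in F_r,\
w(\bar n)=1\text{ in }L\iff w\in N\}.
\]
So some $X_{\bar n}$ contains a non-empty basic open subset $W$ of
$\cA$. Then
\[
w\in N\iff\exists L\in W\ \bigl(w(\bar n)=1\text{ in }L\bigr)
\iff\forall L\in W\ \bigl(w(\bar n)=1\text{ in }L\bigr).
\]
Since $W$ is arithmetical, $N$ is both $\Sigma^1_1$ and $\Pi^1_1$.
\end{proof}

\section{Finite systems with amenable solutions}\label{sec:finite}

Higman's embedding theorem \cite{Hi} lets finitely many equations
impose any recursively enumerable set of relations. Its usual proofs
go through HNN extensions, which create free subgroups. The following
substitute is enough for us. It does not assert that the group
presented by the equations is amenable.

\begin{thm}\label{thm:finite}
Let $R$ be a recursively enumerable set of words in
$x=(x_1,\ldots,x_r)$. From an index for $R$ one can compute a finite
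set $E$ of equations, in $x$ and further variables, such that:
\begin{enumerate}
\item[(a)] in every solution of $E$, in any group, $w(x)=1$ for all
$w\in R$;
\item[(b)] if $G=\langle x\rangle$ is any group in which $w(x)=1$ for
all $w\in R$, then $x$ extends to a solution of $E$ in an overgroup of
$G$ that is elementary over $G$.
\end{enumerate}
\end{thm}

The solution in (b) will consist of piecewise affine maps of $\Q$ and
of functions from $\Q$ to a lamplighter group over $G$. We read the
values of these functions along a geometric progression as the states
of a process in time. Each generator of $G$ is carried by a lamp, and
these lamps drift apart at different speeds. One more lamp travels
between them, spelling out the words of $R$ and testing them. At late
times the traveler is never near two of the other lamps at once, and
this will make the group of functions solvable modulo the finitely
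supported ones. The route is dictated by a register machine. Such
machines were simulated in solvable groups by Kharlampovich \cite{Kh};
we use instead Conway's arithmetic coding \cite{Co}.

\subsection{Two lemmas}

The first lemma is a form of the mitosis of Baumslag, Dyer and Heller
\cite{BDH}. Consider the equations
\begin{equation}\label{eq:mitosis}
[x_i,sx_js^{-1}]=1,\qquad dx_id^{-1}=x_i\,sx_is^{-1}
\qquad(1\leq i,j\leq r).
\end{equation}

\begin{lem}\label{lem:mitosis}
In a solution of \eqref{eq:mitosis}, an element of $\langle x\rangle$
that commutes with $d$ is trivial. Every group $G=\langle x\rangle$
embeds in a group $G^\sharp=\langle x,s,d\rangle$ that satisfies
\eqref{eq:mitosis} and is elementary over $G$.
\end{lem}

\begin{proof}
The equations give $dwd^{-1}=w\,sws^{-1}$ for all
$w\in\langle x\rangle$, and the first statement follows. For the
second, let $S$ be the group of right-continuous step functions
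$\mathbb{R}\to G$ with finitely many jumps and bounded support. It is
a directed union of finite powers of $G$. Form its semidirect product
with the metabelian group of increasing affine maps. Identify $g\in G$
with the function equal to $g$ on $[0,1)$ and to $1$ elsewhere, and
put $s(\xi)=\xi+1$ and $d(\xi)=2\xi$.
\end{proof}

\begin{lem}\label{lem:mover}
Let $A$ be a subgroup and $t,t'$ elements of a group. Suppose that
$t'$ commutes with $t^m$ and that $t'^{-1}t^m$ centralizes $A$. Then an
element that commutes with $A$ and $t'$ commutes with
$t^{mj}At^{-mj}$ for every $j\in\Z$.
\end{lem}

\begin{proof}
We have $t^{mj}=t'^j(t'^{-1}t^m)^j$, so
$t^{mj}At^{-mj}=t'^jAt'^{-j}$.
\end{proof}

\subsection{The lamplighter group}

Put $\ell=2r+2$. We introduce variables $s,d,e,e',\tau,\tau'$ and write
\[
B=\langle x,s,d,e,e'\rangle,\qquad P=\langle B,\tau,\tau'\rangle,
\qquad b[n]=\tau^nb\tau^{-n}\quad(b\in B,\ n\in\Z).
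\]
We call $b[n]$ the \emph{lamp $b$ at height $n$}. Below, a statement
that finitely generated subgroups commute stands for the finitely many
equations between their generators. The first group of equations is:
\begin{enumerate}
\item[(E1)] The equations \eqref{eq:mitosis} hold, and
$e^2=e'^2=[e,e']=1$. The group $\langle x,s,d\rangle$ commutes with
its conjugates by $e$, $e'$ and $ee'$. The element $\tau'$ commutes
with $\tau^\ell$, and $\tau'^{-1}\tau^\ell$ centralizes $B$. For
$0<j<\ell$, the group $B[j]$ commutes with $B$ and $\tau'$.
\end{enumerate}

\begin{lem}\label{lem:fiber}
In every solution of \textup{(E1)}:
\begin{enumerate}
\item $B[n]$ and $B[n']$ commute whenever $n\not\equiv n'\pmod\ell$;
\item if $w\in\langle x\rangle$ and $[wew^{-1},e']$ is central in $P$,
then $w=1$.
\end{enumerate}
\end{lem}

\begin{proof}
By Lemma \ref{lem:mover}, $B[j]$ commutes with $B[\ell a]$ for
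$0<j<\ell$ and $a\in\Z$. Conjugating by powers of $\tau$ gives (1).
For (2), write $w_v=vwv^{-1}$. Then
\[
[wew^{-1},e']=w\cdot w_e^{-1}\,w_{ee'}\,w_{e'}^{-1}.
\]
The left side and the last three factors commute with $d$. Hence so
does $w$, and Lemma \ref{lem:mitosis} applies.
\end{proof}

Given $G=\langle x\rangle$, the \emph{standard solution} of (E1) is
\[
B=G^\sharp\wr\langle e,e'\rangle,\qquad
P=B^{(\Z)}\rtimes\langle\tau,\tau'\rangle.
\]
Here $\langle e,e'\rangle$ is a Klein four-group, $B$ is identified
with the functions supported at $0$, and $\tau(n)=n+1$. The permutation
$\tau'$ adds $\ell$ to the multiples of $\ell$ and fixes the other
integers. The group $\langle\tau,\tau'\rangle$ lies in the centralizer
of $\tau^\ell$ in $\operatorname{Sym}(\Z)$, which is virtually abelian.
So $P$ is elementary over $G$.

Let $c_0=e'$, and let $c_1,\ldots,c_{2r}$ be the letters $x_i^{\pm1}$.

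\begin{lem}\label{lem:metabelian}
In the standard solution, $\langle zez^{-1},c_i\rangle$ is metabelian
for all $z\in G$ and $0\leq i\leq2r$.
\end{lem}

\begin{proof}
Let $\sigma=zez^{-1}$, an involution. For $i=0$ the group is generated
by two involutions. For $i>0$ the element $\sigma c_i\sigma$ lies in
$eGe$, so it commutes with $c_i$, and
$\langle c_i,\sigma c_i\sigma\rangle$ is an abelian subgroup of index
at most $2$.
\end{proof}

\subsection{The route of the traveler}

A sequence $i_0,i_1,\ldots$ in $\{0,\ldots,2r\}$ determines elements
$z_j$ of the free group on $x$, by
\[
z_0=1,\qquad
z_{j+1}=\begin{cases}c_{i_j}z_j&\text{if }i_j\neq0,\\
z_j&\text{if }i_j=0.\end{cases}
\]
Choose a recursive sequence for which
\begin{equation}\label{eq:schedule}
\{z_j:i_j=0\}=R\cup\{1\}.
\end{equation}
To do so, enumerate $R\cup\{1\}$ with repetitions. For each word in
turn, spell it from right to left, insert a $0$, and cancel it again.

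Define $h:\Z\to\Z$ as follows. Put $h(k)=-1$ for $k\leq0$, and
$h(2^j)=i_j(\ell2^j+1)$ for $j\geq0$. For $2^j<k<2^{j+1}$, interpolate
linearly between $h(2^j)$ and $h(2^{j+1})$, and round down to an
integer congruent to $-1$ modulo $\ell$. The slopes are at most
$r(2\ell+1)\cdot2$ in absolute value. Hence
\[
\mu(k)=h(k+1)-h(k)
\]
is a recursive function with values in a finite interval
$J\subseteq\Z$ that can be computed from $r$. Note that $\mu(k)=0$ for
$k<0$.

For $k\in\Z$ let $\sigma(k)=z_jez_j^{-1}$, where $j$ is the number of
terms of $1,2,4,\ldots$ that are smaller than $k$. The lamps at time
$k$ are
\[
\gamma_i(k)=c_i[i(\ell k+1)]\quad(0\leq i\leq2r),\qquad
u(k)=\sigma(k)[h(k)].
\]
In every solution of (E1), and for every $k\in\Z$,
\begin{equation}\label{eq:step}
\begin{aligned}
\gamma_i(k+1)&=\tau^{i\ell}\gamma_i(k)\tau^{-i\ell},\\
u(k+1)&=g\,u(k)\,g^{-1},\quad\text{where }
g=\tau^{\mu(k)}\gamma_1(k)\cdots\gamma_{2r}(k).
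\end{aligned}
\end{equation}
Indeed, by Lemma \ref{lem:fiber}, $\gamma_i(k)$ commutes with
$B[h(k)]$ unless $h(k)\equiv i\pmod\ell$. That happens only when
$k=2^j$ and $i=i_j$, and then $\gamma_i(k)$ and $u(k)$ have the same
height.

Next we code $\mu$ arithmetically, as in \cite{Co}. By Minsky
\cite{Min} there is a register machine which, started with $k\geq0$ in
its first register and the others empty, halts with all registers
empty in a halting state labeled $\mu(k)\in J$. Assign distinct primes
to its registers and states, giving $2$ to the first register. Let $q$
be the prime of the initial state, $q_v$ the prime of the halting
state $v\in J$, and $m$ the product of all the primes used. The code
of a configuration is its state prime times the register primes raised
to the contents of the registers.

A step of the machine multiplies the code by a positive rational
number. This number depends only on the state and on which registers
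are empty, hence only on the code modulo $m$. Its denominator is a
product of distinct primes that divide both $m$ and the code. Use the
multiplier $1$ on residue classes that contain no code of a non-halting
configuration. We obtain fractions $\lambda_a=n_a/n'_a$ in lowest
terms, for $0\leq a<m$, and a map
\[
\Phi:\Z\to\Z,\qquad\Phi(n)=\lambda_an\quad\text{for }n\in a+m\Z.
\]
It fixes each $q_v$, and for $k\geq0$ the orbit of $2^kq$ reaches
$q_{\mu(k)}$.

\subsection{The equations and their consequences}

The remaining variables are $t$; $t_a$ for $0\leq a<m$; $\delta_n$ for
$n=2$ and for $n$ among the $n_a,n'_a$; and
$M,\Theta,C_0,\ldots,C_{2r},U$. Put
$D_a=\delta_{n_a}\delta_{n'_a}^{-1}$.

For $g\in P$ and $n\in\Z$ write $g^{(n)}=t^ngt^{-n}$. We say that an
element $f$ \emph{has value $g$ at $n$}, and write $f(n)\sim g$, if
$(g^{(n)})^{-1}f$ centralizes $P^{(n)}$. For given words $f,g$ and a
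given $n$, this is a finite set of equations. Directly from the
definition, if $f(n)\sim g$ and $f'(n)\sim g'$, then
$(ff')(n)\sim gg'$ and $f^{-1}(n)\sim g^{-1}$. Every value of the
identity is central in $P$.

The set $E$ consists of (E1) and the following equations, for all
relevant indices.
\begin{enumerate}
\item[(E2)] $\delta_nt\delta_n^{-1}=t^n$, and $\delta_n$ centralizes $P$.
\item[(E3)] $t_a$ commutes with $t^m$, and $t_a^{-1}t^m$ centralizes
$P^{(a)}$. The element $M^{-1}D_a^{-1}MD_a$ commutes with $t_a$ and
$P^{(a)}$. Also $M(q_v)\sim\tau^v$.
\item[(E4)] $\Theta$ commutes with $\delta_2$; $C_i$ commutes with
$\Theta^{i\ell}\delta_2$; and $U$ commutes with
$\delta_2MC_1\cdots C_{2r}$. Also $\Theta(q)\sim\tau$,
$C_i(q)\sim\gamma_i(0)$ and $U(q)\sim u(0)$.
\item[(E5)] $U$ commutes with $C_0$.
\end{enumerate}
All the choices were effective in an index for $R$.

\begin{proof}[Proof of Theorem \ref{thm:finite}(a)]
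Consider any solution. By (E2),
$\delta_ng^{(j)}\delta_n^{-1}=g^{(nj)}$ for $g\in P$ and $j\in\Z$, so
\begin{equation}\label{eq:dilate}
f(j)\sim g\iff(\delta_nf\delta_n^{-1})(nj)\sim g.
\end{equation}

Let $n\in a+m\Z$ and suppose that $M(\Phi(n))\sim g$. Since $n'_a$
divides $n$, two applications of \eqref{eq:dilate} give
$(D_a^{-1}MD_a)(n)\sim g$. By (E3) and Lemma \ref{lem:mover}, the
element $M^{-1}D_a^{-1}MD_a$ has value $1$ at $n$. Hence $M(n)\sim g$.
Following the orbit of $2^kq$ backwards from $q_{\mu(k)}$, we find
\[
M(2^kq)\sim\tau^{\mu(k)}\qquad(k\geq0).
\]

The commutation relations in (E4) can be written as
\[
\Theta=\delta_2\Theta\delta_2^{-1},\qquad
C_i=\Theta^{i\ell}(\delta_2C_i\delta_2^{-1})\Theta^{-i\ell},\qquad
U=\delta_2(YUY^{-1})\delta_2^{-1},
\]
where $Y=MC_1\cdots C_{2r}$. By \eqref{eq:dilate}, \eqref{eq:step} and
induction on $k\geq0$,
\[
\Theta(2^kq)\sim\tau,\qquad C_i(2^kq)\sim\gamma_i(k),\qquad
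U(2^kq)\sim u(k).
\]

Now let $w\in R$. By \eqref{eq:schedule} there is $j$ with $i_j=0$ and
$z_j=w$. For $k=2^j$ we have $u(k)=wew^{-1}$ and $\gamma_0(k)=e'$. So
$[U,C_0]$, which is the identity by (E5), has value $[wew^{-1},e']$ at
$2^kq$. This value is central in $P$, and $w=1$ by Lemma
\ref{lem:fiber}.
\end{proof}

\subsection{Construction of a solution}

For $N\geq1$ let $K_N$ be the group of permutations of $\Q$ that
commute with translation by $N$, preserve $N^{-1}\Z$, and agree outside
$N^{-1}\Z$ with a translation by an element of $N^{-1}\Z$. It acts on
the finite set $N^{-1}\Z/N\Z$ with abelian kernel. We have
$K_N\leq K_{N'}$ when $N$ divides $N'$, and multiplication by a
positive fraction $n/n'$ conjugates $K_N$ into $K_{Nnn'}$. Therefore
\[
K=\Bigl(\bigcup_NK_N\Bigr)\rtimes\Q^{\times}_{>0}
\]
is an elementary amenable group of permutations of $\Q$. Each of its
elements is affine, with positive slope, on each part of some finite
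partition of $\Q$.

\begin{proof}[Proof of Theorem \ref{thm:finite}(b)]
Let $P$ be the standard solution of (E1) for $G$. We work in
$P^\Q\rtimes K$ and identify $P$ with the functions supported at $0$.
Put $t(\xi)=\xi+1$ and $\delta_n(\xi)=n\xi$. Let $t_a$ add $m$ on
$a+m\Z$ and fix all other points. These permutations lie in $K$. Note
that a function $f\in P^\Q$ has the value $f(n)$ at $n$ in the sense
defined above.

Let $\Theta$ be the constant function $\tau$. Put $M(\xi)=\tau^v$ if
$\xi$ is an integer whose $\Phi$-orbit reaches $q_v$, and $M(\xi)=1$
if there is no such $v$. Finally put
\[
C_i(2^kq)=\gamma_i(k),\qquad U(2^kq)=u(k)\qquad(k\in\Z),
\]
and let $C_i$ and $U$ equal $1$ elsewhere.

\emph{The equations hold.} (E1) and (E2) are clear. Since
$M(\Phi(n))=M(n)$ for $n\in\Z$, the function $M^{-1}D_a^{-1}MD_a$ is
trivial on $a+m\Z$, which is the support of $t_a$. This gives (E3).
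We have $M(2^kq)=\tau^{\mu(k)}$ for all $k\in\Z$, since for $k<0$ the
point $2^kq$ is not an integer and $\mu(k)=0$. So (E4) follows from
\eqref{eq:step}. For (E5), the lamps $u(k)$ and $\gamma_0(k)$ have
different heights unless $k=2^j$ and $i_j=0$. In that case $z_j=1$ in
$G$, so $u(k)=e$, which commutes with $e'$.

\emph{The group is elementary over $G$.} Let $A$ be the abelian group
generated by the $K$-conjugates of $\Theta$ and $M$. Its elements have
the form $\xi\mapsto\tau^{a(\xi)}$ with $a$ bounded. Let $S$ be the
group generated by the functions
\begin{equation}\label{eq:generators}
\theta\kappa F\kappa^{-1}\theta^{-1},\qquad
\theta\in A,\quad\kappa\in K,\quad F\in\{C_0,\ldots,C_{2r},U\}.
\end{equation}
Then $A$ normalizes $S$, and our solution lies in the group
$(P^{(\Q)}SA)\rtimes K$. It suffices to show that $S$ is metabelian
modulo $P^{(\Q)}$. For this we prove that, if $f_1,\ldots,f_n$ are of
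the form \eqref{eq:generators}, then
$\langle f_1(\xi),\ldots,f_n(\xi)\rangle$ is metabelian for all but
finitely many $\xi\in\Q$. In what follows, constants may depend on
$f_1,\ldots,f_n$ but not on $\xi$.

Let $\theta_a,\kappa_a,F_a$ be the data defining $f_a$. If
$f_a(\xi)\neq1$, then $\kappa_a^{-1}\xi=2^{k_a}q$ for an integer $k_a$,
and the pair $(a,k_a)$ determines $\xi$. If also $f_b(\xi)\neq1$, then
applying $\kappa_b^{-1}\kappa_a$ gives
\[
2^{k_b}=\alpha2^{k_a}+\beta,
\]
where $(\alpha,\beta)$ belongs to a fixed finite subset of
$\Q_{>0}\times\Q$. For $\beta\neq0$ this equation has finitely many
integer solutions. Otherwise, along a sequence of solutions, $k_a$
tends to $-\infty$ or to $+\infty$, so $2^{k_b}$ tends to $\beta$ in
the real or in the $2$-adic absolute value. Then $k_b$, and hence
$k_a$, is eventually constant, which is absurd.

So we may discard finitely many $\xi$ and assume that the integers
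$k_a$ attached to the non-trivial $f_a(\xi)$ lie in an interval
$I=[k-D,k+D]$, where $D$ is constant and $|k|$ is as large as we wish.
Each non-trivial $f_a(\xi)$ is a single lamp. If $F_a=C_i$, it is the
lamp $c_i$ at height $i\ell k+O(1)$. If $F_a=U$, it is the lamp
$\sigma(k_a)$ at height $h(k)+O(1)$, because $h$ has bounded
increments. Lamps at different heights commute, so we need only
consider those at a single height.

Since $|k|$ is large, the lamps at one height involve at most one
$C_i$. If $\sigma$ is constant on $I$, they generate a metabelian
group by Lemma \ref{lem:metabelian}. Otherwise $I$ contains exactly
one power $2^j$, and $i=i_j$ is non-zero. Then $\sigma$ takes two
values on $I$, and they are conjugate by $c_i$. Moreover
$h(k)=i\ell k+O(1)$, so the lamps coming from $U$ can share a height
only with lamps coming from $U$ or from this $C_i$. Lemma
\ref{lem:metabelian} applies again.
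\end{proof}

\section{Generic amenable groups}\label{sec:generic}

We now attach a system $\Sigma_T$ to each recursive tree $T$. Paths of
$T$ will give solutions in $\cC$. Conversely, a solution in $\cC$ will
give a bound on a path, and by compactness a bound is nearly as good
as the path itself. The passage from bounds to hyperarithmetical
information is familiar in recursion theory; see \cite{So}.

\subsection{Pairs with long shortest relations}

The following construction uses the sparsely supported functions of
the classical wreath product embeddings \cite{NN,Ha}; compare
\cite{OO}.

\begin{lem}\label{lem:pairs}
There is a recursive sequence of pairs of words $(a_i,b_i)$ in
$y_1,y_2$ with the following property. For every $p:\N\to\N$ there is
an elementary amenable group $H_p=\langle y_1,y_2\rangle$ in which the
subgroups $\langle a_i,b_i\rangle$ generate their direct sum, and
$v(a_i,b_i)\neq1$ for every non-trivial $v\in F_2$ of length at most
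$p(i)$.
\end{lem}

\begin{proof}
Put $f_j=y_2^{-2^j}y_1y_2^{2^j}$, and
\[
a_i=[f_{4i},f_{4i+1}],\qquad b_i=[f_{4i+2},f_{4i+3}].
\]
In the free group on $g_{4i},\ldots,g_{4i+3}$, the commutators
$[g_{4i},g_{4i+1}]$ and $[g_{4i+2},g_{4i+3}]$ are free. By residual
finiteness there is a finite quotient $Q_i$ in which they satisfy no
non-trivial relation of length at most $p(i)$. Let
$Q=\bigoplus_iQ_i$. In $Q^\Z\rtimes\Z$ let $y_2$ be the shift, and let
$y_1$ be the function with value $g_j$ at $2^j$, for $j\geq0$, and
value $1$ elsewhere.

A non-zero integer is a difference of two powers of $2$ in at most one
way. So the supports of two distinct shifts of $y_1$ share at most one
point. It follows that $H_p$ is metabelian modulo its finitely
supported functions, which form a locally finite group. It also
follows that, for $j\neq j'$, the function $[f_j,f_{j'}]$ is supported
at $0$, where its value is $[g_j,g_{j'}]$. This gives the remaining
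assertions.
\end{proof}

\subsection{Construction of the system $\Sigma_T$}

Fix a recursive tree $T$, variables $x=(x_1,\ldots,x_r)$, and a
recursive list $w_0,w_1,\ldots$ of all words in $x$. We define a
recursively enumerable set $R_T$ of equations in the variables
$x,s,d,y_1,y_2,\alpha,\beta$. It contains \eqref{eq:mitosis}. In
addition, for all $n<k$ and all tuples $v=(v_0,\ldots,v_{k-1})$ of
non-trivial reduced words in $F_2$, put
\begin{align*}
u_v&=v_0(a_0,b_0)\cdots v_{k-1}(a_{k-1},b_{k-1}),\\
T_v&=\{\rho\in T:\rho\text{ has length }k\text{ and }
\rho(i)\leq|v_i|\text{ for all }i<k\},
\end{align*}
and include the equation
\begin{align}
[\,u_vw_nu_v^{-1},\,d\,]&=1
&&\text{if $\rho(n)$ is even for all }\rho\in T_v,\label{eq:even}\\
[\,(u_vw_n)\alpha(u_vw_n)^{-1},\,\beta\,]&=1
&&\text{if $\rho(n)$ is odd for all }\rho\in T_v.\label{eq:odd}
\end{align}
When $T_v$ is empty we include both.

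Let $\Sigma_T$ consist of the finite set of equations that Theorem
\ref{thm:finite} attaches to $R_T$, together with the single
inequation $[\alpha,\beta]\neq1$. It can be computed from $r$ and an
index for $T$.

\subsection{Solutions of $\Sigma_T$}

\begin{prop}\label{prop:complete}
Let $p\in[T]$, and let $G=\langle x\rangle$ be a group in which
$w_n=1$ if and only if $p(n)$ is even. Then $x$ extends to a solution
of $\Sigma_T$ in a group elementary over $G$.
\end{prop}

\begin{proof}
Consider the group
\[
\operatorname{Sym}(3)\wr(G^\sharp\wr H_p),
\]
and let $\alpha,\beta$ be distinct transpositions in
$\operatorname{Sym}(3)$. This group is elementary over $G$, it is
generated by $x,s,d,y_1,y_2,\alpha,\beta$, and $[\alpha,\beta]\neq1$.
By Theorem \ref{thm:finite}(b) it suffices to check that it satisfies
$R_T$. The equations \eqref{eq:mitosis} hold in $G^\sharp$.

Suppose that $u_v\neq1$ in $H_p$. Then $u_vw_nu_v^{-1}$ and $d$ lie in
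different coordinates of $G^\sharp\wr H_p$, so \eqref{eq:even} holds.
Also $u_vw_n\neq1$, so \eqref{eq:odd} holds for the same reason in the
outer wreath product.

Suppose instead that $u_v=1$. By Lemma \ref{lem:pairs}, each
$v_i(a_i,b_i)$ is trivial, so $|v_i|>p(i)$. Thus the initial segment
of $p$ of length $k$ belongs to $T_v$. If \eqref{eq:even} was
included, then $p(n)$ is even, so $w_n=1$ and the equation holds. If
\eqref{eq:odd} was included, then $p(n)$ is odd, so $u_vw_n\neq1$ and
the equation holds.
\end{proof}

\begin{prop}\label{prop:sound}
Let $L\in\cC$ be generated by a solution of $\Sigma_T$. There is a
function $f:\N\to\N$, computable from the word problem of $L$, with
the following property. For each $n$ there is $p\in[T]$ such that
$p\leq f$ pointwise, and $p(n)$ is even if and only if $w_n(x)=1$ in
$L$.
\end{prop}

\begin{proof}
By Theorem \ref{thm:finite}(a) the solution satisfies $R_T$. Since $L$
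does not contain $F_2$, each pair $(a_i,b_i)$ satisfies a non-trivial
relation. Using the word problem we find the first such relation
$v_i$, and put $f(i)=|v_i|$.

Fix $n$. For $k>n$ let $v=(v_0,\ldots,v_{k-1})$, so that $u_v=1$ in
$L$. If $w_n=1$, then \eqref{eq:odd} fails because
$[\alpha,\beta]\neq1$. So this equation was not included, and some
$\rho\in T_v$ has $\rho(n)$ even. If $w_n\neq1$, then \eqref{eq:even}
fails by Lemma \ref{lem:mitosis}, so some $\rho\in T_v$ has $\rho(n)$
odd. In either case $T$ has arbitrarily long nodes that are bounded by
$f$ and have the required parity at $n$. K\"onig's lemma gives $p$.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm:hyp}]
Assume (1), and write $G=\langle x\rangle$. By (K1) and (K2) there is
a recursive tree $T$ with $[T]\neq\emptyset$ such that, for every
$p\in[T]$ and every $n$, the number $p(n)$ is even if and only if
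$w_n=1$ in $G$. By Proposition \ref{prop:complete}, $\Sigma_T$ has a
solution in a member of $\cC$. By Lemma \ref{lem:ec} it has one in
every existentially closed member. By Proposition \ref{prop:sound},
the tuple $x$ in such a solution satisfies exactly the relations of
$G$. This proves (2).

Lemma \ref{lem:ec} shows that (2) implies (3). Baire's theorem shows
that (3) implies (4), and Proposition \ref{prop:omit} shows that (4)
implies (1).
\end{proof}

For the next two proofs we take $r=1$, and we double all entries of
the trees in (K3) and (K4). This does not affect their stated
properties. If such a tree $T$ has an infinite path, then Proposition
\ref{prop:complete} applies with $G$ trivial, so $\Sigma_T$ has a
solution in an elementary amenable group.

\begin{proof}[Proof of Theorem \ref{thm:hard}]
Let $T$ be as in (K3). We have just seen that $\Sigma_T$ has an
elementary amenable solution. Let $L\in\cC$ be generated by a
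solution, and let $f$ be as in Proposition \ref{prop:sound}. The nodes
of $T$ bounded by $f$ form an infinite tree, whose leftmost infinite
path is computable from the Turing jump of $f$. If the word problem of
$L$ were hyperarithmetical, then so would be this path, contrary to
the choice of $T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:theory}]
An existential sentence holds in some member of $\cC$ if and only if
it holds in some member of $\cA$: take the subgroup generated by the
witnesses and multiply it by $\Z$. Since $\cA$ is arithmetical, this
is a $\Sigma^1_1$ condition on the sentence.

Let $T_n$ be as in (K4). By Propositions \ref{prop:complete} and
\ref{prop:sound}, the system $\Sigma_{T_n}$ is solvable in a member of
$\cC$ if and only if $[T_n]\neq\emptyset$. So the condition is
$\Sigma^1_1$-complete, and taking negations gives the first statement.
Since $\Sigma_{T_n}$ has just one inequation, its solvability says
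that $[\alpha,\beta]$ survives in a quotient, belonging to $\cC$, of
the group presented by its equations. This gives the second statement.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:meager}]
Fix a countable group $L$. Suppose that $L'\in\cA$ is existentially
closed and embeds in $L$. By Lemma \ref{lem:ec}, $L'$ contains a
solution of the system in Theorem \ref{thm:hard}. So $L'$ contains a
copy of a finitely generated subgroup $G\leq L$ whose word problem is
not hyperarithmetical. There are only countably many such $G$, and by
Proposition \ref{prop:omit} each of them embeds in only a meager set
of members of $\cA$. The groups that are not existentially closed also
form a meager set. Hence the members of $\cA$ that embed in $L$ form a
meager set.
\end{proof}

\section{Two problems}\label{sec:problems}

Our argument needs a class that excludes free groups but admits the
elementary constructions of Section \ref{sec:finite}. There are
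natural classes that fail each of these requirements.

Sofic groups include the free groups. Solvability of a system in a
sofic group can be expressed in terms of finite permutation models, so
it is an arithmetical condition, and the analogue of Theorem
\ref{thm:theory} is false. We do not know which finitely generated
subgroups are unavoidable in this class.

\begin{problem*}
Is there a generic countable sofic group?
\end{problem*}

For periodic groups the conclusions of Propositions \ref{prop:omit}
and \ref{prop:sound} still hold. However, the solutions that we
construct contain translations and dilations of infinite order.

\begin{problem*}
Is there a generic countable periodic group?
\end{problem*}

\end{document}
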